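\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\B{{\mathbb B}}
\def\T{{\mathbb T}}
\def\Oc{{\mathcal O}}
\def\M{{\mathcal M}}
\def\LL{{\mathcal L}}
\def\FF{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\ord{\mathrm{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sect}[thm]{}

\begin{document}

\title[Abel--Jacobi maps that vanish in one-parameter families]{Abel--Jacobi maps that vanish in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vanishing theorems of Green, Voisin and Nori for Abel--Jacobi invariants concern varieties with many independent transcendental parameters. We show that a single parameter is enough for such vanishing to occur. For every $n\ge5$ we construct complete one-parameter families of $n$-dimensional abelian varieties with an automorphism of order $3$, such that the invariant part of the Abel--Jacobi map for one-cycles is zero on the geometric generic fibre. We also obtain applications to the integral Hodge conjecture and to cyclic cubic threefolds.
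\end{abstract}

\maketitle

\section{Introduction}
This paper deals with algebraic one-cycles on principally polarized complex abelian varieties that carry an action of the ring
$$\Oc=\Z[\omega],\qquad \omega=\exp(2\pi \mathbf{i}/3),$$
and are defined over a field of transcendence degree $1$. We use their reductions at three primes to prove that a part of the Abel--Jacobi map vanishes identically.

We begin with the notation. Put $E=\Q(\omega)$, and write $\bar\Q$ for the algebraic closure of $\Q$ in $\C$. Let $n\ge 5$ be an integer, and let $\Lambda=\Oc^n$ have the standard basis $e_1,\dots,e_n$ and the hermitian form
$$h(x,y)=x_1\bar y_1+\dots+x_{n-1}\bar y_{n-1}-x_n\bar y_n .$$
We write $G$ for the unitary group of $(\Lambda,h)$ and $\B$ for the ball of $h$-negative lines in $\Lambda_\R=\C^n$. A line $u\in\B$ defines a new complex structure on $\Lambda_\R$, equal to $\mathbf{i}$ on $u^{\perp}$ and to $-\mathbf{i}$ on $u$. With this structure the real torus $\T=\Lambda_\R/\Lambda$ becomes an $n$-dimensional abelian variety $A_u$. It is principally polarized by $\pm\mathrm{Tr}_{E/\Q}(h/\sqrt{-3})$, and $\Oc$ acts on it with signature $(n-1,1)$. We write
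$$c=[\Theta]^{n-1}/(n-1)!\in H_2(A_u,\Z)=H_2(\T,\Z)$$
for the minimal class.

Let $\Gamma\subset G$ be the principal congruence subgroup of level $3$. The quotient $M=\Gamma\backslash\B$ is a smooth non-complete algebraic variety of dimension $n-1$. It is a component of a fine moduli space, and so it is defined over $\bar\Q$ together with its abelian scheme. Let $k_u\subset\C$ be the algebraic closure of the field of definition of the image of $u$ in $M$. Then $A_u$ is defined over $k_u$. We call $u$ {\sl transcendental} if $k_u\ne\bar\Q$.

The lattice
$$W=\textstyle\bigwedge^3_{\Oc}\Lambda$$
is the largest torsion-free quotient of $H_3(A_u,\Z)=\bigwedge^3_\Z\Lambda$ on which $\omega$ acts trivially. Hence it is a quotient Hodge structure, and $W_\R/W$ is a quotient of the intermediate jacobian of one-cycles on $A_u$. Let $\Omega$ be the translation-invariant $W_\R$-valued $3$-form on $\T$ given by $\Omega(x,y,z)=x\wedge y\wedge z$. For a piecewise smooth $2$-cycle $Y$ on $\T$ that bounds a $3$-chain $D$, we put
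$$\alpha(Y)=\int_D\Omega\ \in\ W_\R/W .$$
If $Y$ is an algebraic one-cycle on $A_u$, then $\alpha(Y)$ is the image of its Abel--Jacobi invariant.

Green \cite{Green} and Voisin (see \cite[Ch. 7]{VoisinBook}) proved that the Abel--Jacobi map of a very general hypersurface of degree at least $6$ in $\P^4$ has torsion image. Nori \cite{Nori} obtained far-reaching results of the same kind. These theorems rest on the exactness of Koszul complexes attached to the derivative of the period map, and they need families with many parameters. Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that the minimal class is not algebraic on a very general principally polarized abelian variety of dimension at least $4$, and that a very general cubic threefold is not stably rational (see also \cite{ES}). They use degenerations over a base of large dimension. It is natural to ask how many transcendental parameters such phenomena require.

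Our main result shows that one parameter suffices.

\begin{thm}\label{main}
Let $n\ge5$ and let $\mathcal U$ be a nonempty open subset of $\B$. There is a smooth irreducible projective curve $S\subset M$, defined over $\bar\Q$, whose preimage $\tilde S\subset\B$ meets $\mathcal U$, and such that the following assertions hold for every transcendental $u\in\tilde S$.
\begin{itemize}
\item[(i)] $\End(A_u)=\Oc$. In particular, $A_u$ is simple.
\item[(ii)] $\alpha(Y)=0$ for every homologically trivial algebraic one-cycle $Y$ on $A_u$.
\item[(iii)] The homology class of every curve on $A_u$ is an even multiple of $c$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
Let $k\ne\bar\Q$ be an algebraically closed subfield of $\C$.
\begin{itemize}
\item[(a)] For every $n\ge5$ there is a smooth projective $n$-dimensional variety $X$ over $k$ with $b_3(X)=2\binom n3$, such that the image of the Abel--Jacobi map for one-cycles on $X_\C$ is killed by $3$. In particular, this image is finite.
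\item[(b)] There is a cubic form $f\in k[x_0,\dots,x_3]$ such that the threefold $x_4^3=f(x_0,\dots,x_3)$ is smooth and is not stably rational over $\C$.
\end{itemize}
\end{cor}

\begin{rem}
Our method says nothing about varieties over $\bar\Q$, and the curves $S$ are not explicit. The condition $n\ge5$ cannot be weakened: for $n=4$ the general $A_u$ is the jacobian of a curve $y^3=f_6(x)$, so $c$ is algebraic. Stably rational smooth cubic threefolds over $\Q$ were found by Tschinkel and Zhang \cite{TZ}.
\end{rem}

\begin{rem}
Here is an outline of the proof. A cycle on $A_u$ spreads out over a finite cover of $S$ whose degree and ramification are unknown. We choose $S$ so that its whole reduction at $7$ lies in a deep Newton stratum. Cutting out complete subvarieties by successive Hasse invariants is an idea that goes back to Oort \cite{Oort}. The resulting bound on Frobenius slopes is inherited by all finite covers of $S$. An argument of the type of Deligne's integrality theorem \cite[Exp. XXI]{SGA7} then shows that $\alpha(Y)$ is torsion.

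We also arrange that $S$ reaches the boundary of $M$ modulo $13$ and $19$. This confines the torsion values of $\alpha$ to a proper subgroup, and an irreducibility property of $G$ forces them to vanish. Bloch and Esnault \cite{BE} combined a local quotient with irreducibility in a similar way in their work on coniveau, and Gabber's method (see \cite{CT}) makes a related use of degenerations. Assertion (iii) is deduced from (ii) by computing a volume in the style of Harris \cite{Harris}.
\end{rem}

The plan of the paper is as follows. Section \ref{group} treats the action of $G$ on $W_\R/W$. The curves $S$ are constructed in Section \ref{curves}. In Section \ref{cycles} we study algebraic cycles and prove Theorem \ref{main} and Corollary \ref{cor}. The Appendix (Section \ref{appen}) contains the computation of a cocycle that is used in Section \ref{group}.

\section{Unitary groups and cycles on real tori}\label{group}

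\begin{sect}{\bf The module $W$}.
The vectors $e_{ijk}=e_i\wedge e_j\wedge e_k$ with $i<j<k$ form an $\Oc$-basis of $W$. The group $G$ contains the permutations of $e_1,\dots,e_{n-1}$. It contains the diagonal matrices $d_i$ that multiply $e_i$ by $-\omega$ and fix the other basis vectors. It also contains the complex reflection
$$\rho(x)=x+\omega^2h(x,r)\,r,\qquad r=e_1+e_2+e_n,$$
because $h(r,r)=1$ and $1+\omega^2=-\omega$. Note that $1+\omega$ is a unit of $\Oc$.
\end{sect}

\begin{lem}\label{irred}
For every maximal ideal $\mathfrak l$ of $\Oc$, the representation of $G$ on $W/\mathfrak lW$ is irreducible over $\Oc/\mathfrak l$.
\end{lem}

\begin{proof}
Since $-\omega\not\equiv1 \bmod\mathfrak l$, the group generated by the $d_i$ acts on the vectors $e_{ijk}$ by pairwise distinct characters. So a $G$-stable subspace is spanned by some of these vectors. Up to sign, they form two orbits under the permutations of $e_1,\dots,e_{n-1}$, represented by $e_{134}$ and $e_{34n}$. The coefficient of $e_{34n}$ in $\rho(e_{134})$ and the coefficient of $e_{134}$ in $\rho(e_{34n})$ are $\pm\omega^2$. The assertion follows.
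\end{proof}

\begin{sect}{\bf A cocycle}.
For $a,b\in\Lambda$ we write $[a,b]$ for the $2$-cycle
$$(\R/\Z)^2\to\T,\qquad (s,t)\mapsto sa+tb.$$
Its homology class is $a\wedge b\in\bigwedge^2_\Z\Lambda$. Up to signs, the vectors $e_i,\omega e_i$ form a symplectic basis of $\Lambda$. Hence there are signs $\epsilon_i$ such that
$$z_0=\sum_{i=1}^n\epsilon_i[e_i,\omega e_i]$$
has class $c$. The group $G$ acts on $\T$ and fixes $c$, and $\alpha(\gamma Y)=\gamma\alpha(Y)$ for all $\gamma\in G$. We put
$$\kappa(\gamma)=\alpha(\gamma z_0-z_0)\in W_\R/W.$$
If $Z$ is a $2$-cycle of class $mc$, then
\begin{equation}\label{affine}
\alpha(\gamma Z-mz_0)=\gamma\,\alpha(Z-mz_0)+m\,\kappa(\gamma).
\end{equation}
By Theorem \ref{cocycle} below, for $\gamma=(\gamma_{il})\in G$ we have
\begin{equation}\label{kappa}
\kappa(\gamma)=\frac12\sum_{i<j<k}\Big(\sum_{l=1}^n\gamma_{il}\gamma_{jl}\gamma_{kl}\Big)e_{ijk}\ \bmod W.
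\end{equation}
\end{sect}

\begin{lem}\label{even}
Suppose that $m\in\Z$ and $t\in W_\R/W$ satisfy $\gamma t+m\kappa(\gamma)=t$ for all $\gamma\in G$. Then $m$ is even.
\end{lem}

\begin{proof}
By \eqref{kappa}, $\kappa(d_i)=0$. So every $d_i$ fixes $t$, and every coordinate of $t$ is killed by the unit $1+\omega$. Thus $t=0$ and $m\kappa(\rho)=0$. On the other hand,
$$\sum_l\rho_{1l}\rho_{2l}\rho_{nl}=2\omega^4(1+\omega^2)+\omega^4(1-\omega^2)\equiv\omega^2 \bmod 2\Oc.$$
Therefore $\kappa(\rho)$ has order exactly $2$.
\end{proof}

\section{Complete curves with prescribed reductions}\label{curves}

\begin{sect}{\bf Integral models}.
Choose a number field $F$ with $E\subset F\subset\C$ over which $M$, its abelian scheme with all its structures, and the action of the finite group $\bar G=G/\Gamma$ are defined. The primes $7$, $13$ and $19$ split in $\Oc$. Fix a place $v$ of $F$ above $7$, and a set $\Sigma$ consisting of one place above $13$ and one place above $19$. Let $R\subset F$ be the semilocal ring of these three places.

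Let $\mathcal A_{n,3}$ be the moduli scheme over $R$ of principally polarized abelian $n$-folds with a level $3$ structure. Its minimal compactification $\mathcal A^*_{n,3}$ is projective, and the Hodge line bundle extends to an ample line bundle on it \cite[Ch. V, Sect. 2]{FC}. The variety $M$ is finite over the generic fibre of $\mathcal A_{n,3}$. Let $\M\subset\M^*$ be the normalizations of $\mathcal A_{n,3}\subset\mathcal A^*_{n,3}$ in $M$, and let $\LL$ be the Hodge line bundle on $\M^*$.

The scheme $\M^*$ is integral, and it is flat and projective over $R$ with fibres of pure dimension $n-1$. The bundle $\LL$ is ample, and $\bar G$ acts on $(\M^*,\LL)$ by changing the level structure. The action of $\Oc$ extends to the abelian scheme $\mathcal A$ over the normal scheme $\M$ \cite[Ch. I, Prop. 2.7]{FC}. The boundary $\M^*\setminus\M$ is proper over $R$ and has nonempty generic fibre, so it meets every fibre.
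\end{sect}

\begin{lem}\label{boundary}
Let $K$ be a finite extension of the completion of $F$ at one of our three places, with residue characteristic $p$. Let $A$ be the abelian variety attached to a point of $M(K)$ that specializes to the boundary. Then $A$ has semistable reduction, with toric part of dimension $2$ and abelian part $B$ of dimension $n-2$. Moreover, $B[\mathfrak q^\infty]$ is \'etale for one of the two primes $\mathfrak q$ of $\Oc$ above $p$, and $B$ is ordinary.
\end{lem}

\begin{proof}
The reduction is semistable because of the level structure, and it is bad by hypothesis. The character group of the toric part is an $\Oc$-module of some rank $s\ge1$, so the Lie algebra of the toric part has signature $(s,s)$. Hence $s=1$ and $B$ has signature $(n-2,0)$. One of the two summands of $B[p^\infty]$ therefore has dimension $0$ and height $n-2$.
\end{proof}

\begin{sect}{\bf Newton strata}.
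Over the fibre $\M_v$ we have $\mathcal A[7^\infty]=\HH\times\HH'$. Here $\HH=\mathcal A[\mathfrak p^\infty]$ has dimension $1$ and height $n$, for a suitable prime $\mathfrak p$ of $\Oc$ above $7$, and $\HH'$ is dual to $\HH$. Put $N_1=\M^*_v$. For $2\le j\le n-1$, let $N_j\subset\M_v$ be the locus where the connected part of $\HH$ has height at least $j$. These sets are $\bar G$-stable, and we give them their reduced structures.
\end{sect}

\begin{lem}\label{hasse}
For $1\le j\le n-2$, the set $N_{j+1}$ is the zero set of a section of a positive power of $\LL$ on $N_j$. In particular, it is closed in $\M^*_v$.
\end{lem}

\begin{proof}
For $j=1$ we use the Hasse invariant. It extends to the minimal compactification, and it vanishes at a boundary point only if the corresponding abelian part is not ordinary (see \cite[Sect. III.2 and III.3]{Scholze}). By flatness and Lemma \ref{boundary}, it has no zeros on the boundary of $\M_v^*$. So its zero set is $N_2$.

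Let $j\ge2$. On $N_j$, multiplication by $7$ in the formal group of $\HH$ has the form $a_jx^{7^j}+\cdots$. The coefficient $a_j$ is a section of $\underline\omega_{\HH}^{\otimes(7^j-1)}$ whose zero set is $N_{j+1}$; here $\underline\omega$ denotes invariant differentials. Let $\mathcal D$ be the determinant of the $\Oc$-eigenspace of $H^1_{\mathrm{dR}}(\mathcal A/N_j)$ that contains $\underline\omega_\HH$. The Hodge filtration gives
$$\mathcal D\cong\underline\omega_\HH\otimes(\det\underline\omega_{\HH'})^{-1}\cong\underline\omega_\HH^{\otimes2}\otimes\LL^{-1}.$$
The graded pieces of the conjugate filtration are the Frobenius pullbacks of those of the Hodge filtration. Hence $\mathcal D\cong\mathcal D^{\otimes7}$, that is, $\LL^{\otimes6}\cong\underline\omega_\HH^{\otimes12}$. Thus $a_j^2$ is a section of $\LL^{\otimes(7^j-1)}$.
\end{proof}

\begin{thm}\label{curve}
There is a smooth geometrically irreducible $\bar G$-stable projective curve $S\subset M$ over $F$ with the following properties.
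\begin{itemize}
\item[(a)] The preimage $\tilde S\subset\B$ is connected and meets $\mathcal U$.
\item[(b)] The fibre at $v$ of the closure of $S$ in $\M^*$ is contained, as a set, in $N_{n-1}$.
\item[(c)] For each $w\in\Sigma$ there are a finite extension $K$ of $F_w$ and an $F$-embedding $F(S)\hookrightarrow K$ such that the resulting point of $M(K)$ specializes to the boundary.
\end{itemize}
\end{thm}

\begin{proof}
For each $w\in\Sigma$, choose a closed boundary point $x_w\in\M_w^*$. We construct $\bar G$-invariant sections $f_1,\dots,f_{n-2}$ of positive powers of $\LL$ on $\M^*$ such that, for each $j$:
\begin{enumerate}
\item the zero set of $f_j$ on $N_j$ is $N_{j+1}$;
\item for $w\in\Sigma$, the common zero set $Z_{j,w}$ of $f_1,\dots,f_j$ in $\M_w^*$ contains $x_w$ and has pure dimension $n-1-j$.
\end{enumerate}
Suppose that $f_1,\dots,f_{j-1}$ are given. The components of $Z_{j-1,w}$ have dimension $n-j\ge2$. So some power of $\LL$ has a section on $Z_{j-1,w}$ that vanishes at $x_w$ but does not vanish identically on any component. On $N_j$ we take the section of Lemma \ref{hasse}. The three closed subsets in question are disjoint. By Serre's vanishing theorem, suitable powers of the three sections extend to a single section on $\M^*$. The product $f_j$ of its $\bar G$-translates satisfies (1) and (2).

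Replacing the $f_j$ by powers, we may assume that they all lie in one module $V=H^0(\M^*,\LL^{\otimes m})^{\bar G}$, and that $V$ has no base points on the generic fibre. As $\LL$ is ample, $V$ defines a finite morphism from that fibre to a projective space. Conditions (1) and (2) persist when we add to the $f_j$ elements of $7\cdot13\cdot19\cdot V$, and this subgroup is dense in $V\otimes_R\C$.

By Bertini's theorem and \cite[Theorem 1.1]{FL}, the common zero scheme in $M_\C$ of $n-2$ general elements of $V\otimes_R\C$ is a smooth irreducible curve whose fundamental group maps onto $\pi_1(M(\C))=\Gamma$. The tuples having a transversal common zero in the image of $\mathcal U$ form a nonempty open set in the complex topology. So we may assume that the common zero scheme $S\subset M$ of the $f_j$ is a smooth geometrically irreducible curve satisfying (a).

Let $\mathcal S\subset\M^*$ be the common zero scheme of the $f_j$. By (1), its fibre at $v$ has underlying set $N_{n-1}$, which does not meet the boundary. By properness, the generic fibre of $\mathcal S$ does not meet the boundary either. Hence this generic fibre is $S$, the curve $S$ is projective, and (b) holds.

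Every component of $\mathcal S$ through $x_w$ has dimension at least $n-(n-2)=2$, whereas $\dim\mathcal S_w=1$. So $x_w$ lies in the closure of $S$. For some finite extension $K/F_w$, the points of $S(K)$ that specialize to $x_w$ therefore form a nonempty open set. This set is uncountable because $S$ is smooth. So it contains a point that is not algebraic over $F$, which proves (c).
\end{proof}

\section{Slopes, degenerations and algebraic cycles}\label{cycles}

From now on $S$ is a curve as in Theorem \ref{curve}. Then $\tilde S$ is $G$-stable, and the monodromy group of every nonempty Zariski open subset of $S$ is $\Gamma$. By Borel's density theorem, every subgroup of finite index in $\Gamma$ is Zariski dense in $\mathrm{SU}(n-1,1)$. In particular, such a subgroup has no nonzero invariants in $W$.

\begin{sect}\label{classes}{\bf Abel--Jacobi classes}.
Let $\ell$ be a prime and $\Oc_\ell=\Oc\otimes\Z_\ell$. For an abelian scheme $A$ with an action of $\Oc$, over a base on which $\ell$ is invertible, we put $W_\ell=\bigwedge^3_{\Oc_\ell}T_\ell A$.

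Let $A$ be defined over a field $L$ of characteristic zero. Let $Y$ be a homologically trivial one-cycle on $A$ with geometrically irreducible components, and let $f\colon C\to A$ be the normalization of its support. Over $\bar L$, the homology of the cone of $f$ with coefficients in $\Z_\ell$ fits into an exact sequence of Galois modules
\begin{equation}\label{cone}
0\to H_3(A)\to H_3(f)\to H_2(C)\to H_2(A).
\end{equation}
Here $H_3(A)=\bigwedge^3_{\Z_\ell}T_\ell A$, and $H_3(f)$ is dual to the relative cohomology group $H^3(f)$. We pull back \eqref{cone} along $Y\colon\Z_\ell(1)\to H_2(C)$ and push it out along $H_3(A)\to W_\ell$. This gives a class
$$a_\ell(Y)\in H^1(L,W_\ell(-1)).$$
The same construction applies to smooth proper families over a curve $U$. With Betti homology it gives a class $a(Y)\in H^1(U(\C),W)$. The two classes agree in $H^1(U_\C,W_\ell(-1))$ under the comparison isomorphism.
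\end{sect}

\begin{sect}{\bf Slopes}.
The algebra $E_2=E\otimes\Q_2$ is a field. Extend the $\mathfrak p$-adic valuation of $E$ in any way to a $\Q$-valued valuation $\ord$ on an algebraic closure of $E_2$. If $\beta$ is an eigenvalue of a geometric Frobenius element of a field with $q=7^a$ elements, we call $\ord(\beta)/\ord(q)$ its {\sl slope}. The twist $(-1)$ increases slopes by $1$.
\end{sect}

\begin{lem}\label{slopes}
Let $X$ be a projective curve over $\F_q$, possibly singular and reducible, and let $\FF$ be a lisse $E_2$-sheaf on $X$. If all slopes of $\FF$ at closed points are at least $\sigma$, then so are all slopes on $H^1(X_{\bar\F_q},\FF)$.
\end{lem}

\begin{proof}
The assertion holds for $H^0$ and $H^2$. Indeed, the first embeds in a sum of stalks, and the second is a quotient of a sum of stalks twisted by $(-1)$. Put $P_i(t)=\det(1-t\,\mathrm{Fr}\mid H^i)$. The trace formula gives
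$$P_1(t)=P_0(t)P_2(t)\prod_x\det(1-t^{\deg x}\,\mathrm{Fr}_x\mid\FF_x)^{-1}.$$
The power series $\sum b_it^i$ with $\ord(b_i)\ge i\sigma\,\ord(q)$ for all $i$ form a $t$-adically closed ring. It contains every factor on the right, and hence it contains $P_1$. The Newton polygon of $P_1$ gives the result.
\end{proof}

\begin{thm}\label{noTate}
Let $U$ be a smooth geometrically connected curve over a finite extension $F'$ of $F$, with a nonconstant morphism to $S$. Put $\FF=W_2(-1)\otimes\Q$. Then $H^1(U_{\bar\Q},\FF)$ has no nonzero vectors fixed by $\Gal(\bar\Q/F')$.
\end{thm}

\begin{proof}
The sheaf $\FF$ is lisse on $\M$. Let $x\in N_{n-1}$ be a closed point with residue field $\F_q$, and let $j\ge n-1\ge4$ be the height of the connected part of $\HH_x$. The characteristic polynomial of the Frobenius endomorphism of $\mathcal A_x$ on the $E_2$-vector space $T_2\mathcal A_x\otimes\Q$ has coefficients in $E$. For its roots $\beta_1,\dots,\beta_n$, the numbers $\ord(\beta_i)/\ord(q)$ are the Newton slopes of $\HH_x$. So $j$ of them equal $1/j$ and the others are $0$. The eigenvalues of the geometric Frobenius on $\FF_x$ are the numbers $q/(\beta_{i_1}\beta_{i_2}\beta_{i_3})$ with $i_1<i_2<i_3$. Their slopes are at least
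$$1-3/j\ge1/4.$$

Let $S'$ be the smooth compactification of $U$, and fix a place of $F'$ above $v$. Over a suitable finite extension $K$ of the completion, $S'$ has a semistable model to which the morphism $S'\to\M^*$ extends. By Theorem \ref{curve}(b), its special fibre $X$ maps into $N_{n-1}$. So the model maps into $\M$, and $\FF$ is lisse on it. We may assume that the nodes of $X$, their branches, and the points of $S'\setminus U$ are rational. The vanishing cycle sequence \cite[Exp. XV]{SGA7} and the Gysin sequence give exact sequences of $\Gal(\bar K/K)$-modules
$$H^1(X_{\bar\F_7},\FF)\to H^1(S'_{\bar K},\FF)\to\bigoplus_{\text{nodes }x}\FF_x(-1),$$
$$H^1(S'_{\bar K},\FF)\to H^1(U_{\bar K},\FF)\to\bigoplus_{s\in S'\setminus U}\FF_s(-1).$$
Each $\FF_s$ is isomorphic to the stalk of $\FF$ at the reduction of $s$. By Lemma \ref{slopes}, any lift of the geometric Frobenius acts on $H^1(U_{\bar K},\FF)$ with all slopes at least $1/4$. In particular, $1$ is not an eigenvalue.
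\end{proof}

\begin{sect}\label{degen}{\bf Degenerations}.
Let $K$, $p$, $A$ and $B$ be as in Lemma \ref{boundary}, and let $\ell\ne p$. By \cite[Exp. IX]{SGA7}, the module $T=T_\ell A$ has a Galois-stable filtration $T_t\subset T_f\subset T$ with $T_f/T_t=T_\ell B$. The $\Oc_\ell$-modules $T_t$ and $T/T_f$ are free of rank $1$. The inertia group acts trivially on $T/T_t$, and the Galois group acts on $T/T_f$ through a finite group. The module
$$Q=(T/T_f)\otimes_{\Oc_\ell}\textstyle\bigwedge^2_{\Oc_\ell}T_\ell B$$
is a Galois-equivariant quotient of $W_\ell$. It is free of positive rank over $\Oc_\ell$.
\end{sect}

\begin{lem}\label{local}
\begin{itemize}
\item[(a)] No nonzero vector of $Q(-1)\otimes\Q$ is fixed by an open subgroup of $\Gal(\bar K/K)$.
\item[(b)] Let $Y$ be a homologically trivial one-cycle on $A_{\bar K}$. Then the image of $a_\ell(Y)$ in $H^1(K',Q(-1))$ is zero for all sufficiently large finite extensions $K'/K$.
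\end{itemize}
\end{lem}

\begin{proof}
Let $q$ be the cardinality of the residue field of $K$. Since $B[\mathfrak q^\infty]$ is \'etale, all roots of the characteristic polynomial over $E$ of the Frobenius endomorphism of $B$ are $\mathfrak q$-adic units. Hence, for any two such roots $\beta$ and $\beta'$,
\begin{equation}\label{notroot}
\beta\beta'/q\ \text{ is not a root of unity.}
\end{equation}
This proves (a).

To prove (b), we may enlarge $K$. So we assume that the components of $Y$ are defined over $K$, and that $A$ has a regular projective model $\mathcal P$ \cite{Kunnemann}. Extend $f\colon C\to A$ to a morphism $\phi\colon\mathcal C\to\mathcal P$, where $\mathcal C$ is a proper flat model of $C$. We base change both models to the ring of integers of $K^{\mathrm{nr}}$, and we take cohomology with coefficients in $\Oc_\ell$. Put
$$P_0=\Hom_{\Oc_\ell}(T/T_f,\Oc_\ell)\ \subset\ P_1=\Hom_{\Oc_\ell}(T/T_t,\Oc_\ell)\ \subset\ H^1(A_{\bar K}).$$
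Then $P_0$ has weight $0$ and $P_1/P_0$ has weight $1$.

The classes in $P_1$ are fixed by inertia. So they lift uniquely to classes in $H^1(A_{K^{\mathrm{nr}}})$ that vanish at the origin. Their residues along the components of the special fibre of $\mathcal P$ lie in a torsion-free module of weight $2$, and are therefore zero. By purity, we may regard $P_1$ as a Galois submodule of $H^1(\mathcal P)$.

By proper base change, $H^2(\mathcal C)=\bigoplus_DH^2(D)$, where $D$ runs through the normalizations of the reduced components of the special fibre of $\mathcal C$. Each $H^1(D)$ is torsion-free of weight $1$, so $P_0$ restricts to zero on $D$. Hence
\begin{equation}\label{cup}
\phi^*\lambda\cup H^1(\mathcal C)=0\qquad\text{for all }\lambda\in P_0 .
\end{equation}
It follows that the cup product $P_1\otimes P_1\to H^2(\mathcal C)$ factors through $(P_1/P_0)^{\otimes2}$. The geometric Frobenius has eigenvalues $\beta\beta'$ on the latter module. By \eqref{notroot}, this cup product is zero.

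Thus, for $x,y\in P_1$, the class $x\cup y$ lifts to a class $b$ in the relative group $H^2(\phi)$. This lift is unique up to the image of $H^1(\mathcal C)$. By \eqref{cup}, for $\lambda\in P_0$ the class $\lambda\cup b\in H^3(\phi)$ does not depend on the choice of $b$. Restricting to geometric generic fibres, we obtain a Galois-equivariant $\Oc_\ell$-linear map
$$\tau\colon P_0\otimes P_1\otimes P_1\to H^3(f)$$
that lifts the cup product $\mu\colon P_0\otimes P_1\otimes P_1\to H^3(A_{\bar K})$.

The map $\tau$ sends $\ker\mu$ into the image of $H^2(C_{\bar K})$, on which Frobenius acts by $q$. By weights and \eqref{notroot}, $q$ is not an eigenvalue on $P_0\otimes P_1\otimes P_1$. So $\tau(\ker\mu)$ is torsion. The image of $\mu$ is
$$P_0\wedge P_1\wedge P_1=\Hom_{\Oc_\ell}(Q,\Oc_\ell).$$
Dualizing $\tau$, we get a Galois-equivariant map $H_3(f)\to Q$ that extends $H_3(A)\to Q$. Therefore the pushout of \eqref{cone} to $Q$ splits, which proves (b).
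\end{proof}

\begin{sect}\label{spread}{\bf Spreading out}.
Let $u\in\tilde S$ be transcendental, so that $k_u$ is an algebraic closure of $F(S)$. A one-cycle on $A_u$ over $k_u$ spreads out over a smooth geometrically connected curve $U$ defined over a number field $F'\subset\C$. We may assume that $U$ is finite \'etale over an open subset $S^\circ$ of $S_{F'}$, and that the normalized components of the cycle form smooth proper families over $U$.

The preimage of $S^\circ(\C)$ in $\tilde S$ is connected and contains all the transcendental points of $\tilde S$. Any path in it from $u$ to a transcendental point $u'$ lifts to $U(\C)$. Along this lift, our cycle moves continuously in $\T$ to a cycle on $A_{u'}$ that is defined over $k_{u'}$.
\end{sect}

\begin{lem}\label{torsion}
Let $u\in\tilde S$ be transcendental.
\begin{itemize}
\item[(a)] Let $Y$ be a homologically trivial one-cycle on $A_u$ over $k_u$. Then $\alpha(Y)$ is torsion, and it is constant along the paths of Subsection \ref{spread}.
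\item[(b)] For every prime $\ell$ there is a nonzero free quotient $Q$ of the $\Oc_\ell$-module $W\otimes\Z_\ell$ such that, for all $Y$ as in {\rm(a)}, the $\ell$-primary part of $\alpha(Y)$ maps to zero in $Q\otimes\Q_\ell/\Z_\ell$.
\end{itemize}
\end{lem}

\begin{proof}
Spread $Y$ out over $U$. The image of $a(Y)$ in $H^1(U_{\bar\Q},W_2(-1))$ comes from $a_2(Y)\in H^1(U,W_2(-1))$, so it is Galois-invariant. By Theorem \ref{noTate}, $a(Y)$ is torsion.

The class $a(Y)$ is the class of the extension of local systems underlying an extension
$$0\to W\to\mathcal E\to\Z(1)\to0$$
of variations of mixed Hodge structure of geometric origin. At each point, the class of this extension of mixed Hodge structures is the value of $\alpha$. Since $a(Y)$ is torsion and $W$ has no monodromy invariants, the invariants of $\mathcal E_\Q$ form a line complementary to $W_\Q$. By the theorem of the fixed part \cite{SZ}, this line is a mixed Hodge substructure in every fibre. So $\alpha$ takes only torsion values on $U(\C)$. Being continuous, it is constant along paths. This proves (a). It also shows that $t=\alpha(Y)$ is a monodromy invariant of $W_\Q/W$, and that $a(Y)$ is, up to sign, its image under the Bockstein map.

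Given $\ell$, choose $w\in\Sigma$ not dividing $\ell$. Extend the embedding $F(S)\hookrightarrow K$ of Theorem \ref{curve}(c) to an embedding $k_u\hookrightarrow\bar K$. Then Subsection \ref{degen} provides a quotient $Q$ of $W_\ell=W\otimes\Z_\ell$ that does not depend on $Y$.

Since $H^0(U_{\bar\Q},W_\ell)=0$, the restriction map
$$H^1(U,W_\ell(-1))\to H^1(U_{\bar\Q},W_\ell(-1))$$
is injective. So $a_\ell(Y)$ is torsion, and it is the Bockstein image of some
$$t_\ell\in H^0(U,W_\ell(-1)\otimes\Q_\ell/\Z_\ell).$$
The Bockstein map on $U_{\bar\Q}$ is injective as well. Therefore $t_\ell$ is, up to sign and the usual trivialization of $\Z_\ell(1)$, the $\ell$-primary part of $t$.

Now restrict to a sufficiently large finite extension $K'$ of $K$ that contains the image of $F'(U)$. By Lemma \ref{local}(b), the image of $t_\ell$ in $Q(-1)\otimes\Q_\ell/\Z_\ell$ is killed by the Bockstein map to $H^1(K',Q(-1))$. That map is injective by Lemma \ref{local}(a). This proves (b).
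\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take the curve $S$ of Theorem \ref{curve}.

Every endomorphism of $A_u$ spreads out over a finite cover of an open subset of $S$. So it commutes with a subgroup of finite index in $\Gamma$, and hence with $\mathrm{SU}(n-1,1)$. The commutant of this group in $\End_\R(\C^n)$ is $\C$. This proves (i). It follows that $A_u$ has Picard number $1$. Since $c$ is indivisible, the class of every one-cycle on $A_u$ lies in $\Z c$.

For a transcendental $u\in\tilde S$, let $\Delta_u\subset\Z\times(W_\R/W)$ be the group of pairs
$$\big(m,\ \alpha(Z-mz_0)\big),$$
where $Z$ is a one-cycle on $A_u$ over $k_u$ and $mc$ is its class. The automorphism $[-1]$ fixes $z_0$ and changes the sign of $\Omega$. So
$$2\alpha(Z-mz_0)=\alpha(Z-[-1]Z).$$
By Lemma \ref{torsion}(a) and continuity, $\alpha(Z-mz_0)$ is torsion and is constant along the paths of Subsection \ref{spread}. Hence $\Delta=\Delta_u$ does not depend on $u$. Each $\gamma\in G$ is an isomorphism from $A_u$ to $A_{\gamma u}$ defined over $k_u=k_{\gamma u}$, and $\gamma u\in\tilde S$. By \eqref{affine},
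\begin{equation}\label{stable}
(m,t)\in\Delta\ \Longrightarrow\ (m,\gamma t+m\kappa(\gamma))\in\Delta .
\end{equation}

Let $N$ be the $\Oc$-submodule of $W_\Q/W$ generated by all $t$ with $(0,t)\in\Delta$. It is $G$-stable by \eqref{stable}. Suppose that $N\ne0$. Then $N$ has nonzero $\mathfrak l$-torsion for some maximal ideal $\mathfrak l$ of $\Oc$, lying above a prime $\ell$. By Lemma \ref{irred}, $N$ contains $\mathfrak l^{-1}W/W$. Let $Q$ be as in Lemma \ref{torsion}(b). The $\ell$-primary part of $N$ maps to zero in $Q\otimes\Q_\ell/\Z_\ell$, whereas $\mathfrak l^{-1}W/W$ maps onto $\mathfrak l^{-1}Q/Q\ne0$. This contradiction shows that $N=0$.

So (ii) holds for cycles over $k_u$. An arbitrary complex cycle is a member of an algebraic family of cycles parametrized by a smooth irreducible $k_u$-variety. The $k_u$-points of this variety are dense in the complex topology, and $\alpha$ is continuous in the family. This proves (ii).

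Finally, let $mc$ be the class of a curve on $A_u$. By the same remark, it is the class of a cycle over $k_u$. So $(m,t)\in\Delta$ for some $t$, and $t$ is unique because $N=0$. By \eqref{stable}, $\gamma t+m\kappa(\gamma)=t$ for all $\gamma\in G$. Lemma \ref{even} shows that $m$ is even, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $k\ne\bar\Q$, there is a transcendental $u\in\tilde S$ with $k_u\subset k$. Put $A=A_u$.

(a) The quotient $A/\langle\omega\rangle$ has isolated cyclic quotient singularities. Let $X$ be obtained by resolving them torically. There is a morphism $\pi\colon\tilde A\to X$ of degree $3$, where $\tilde A\to A$ is a sequence of blowups with smooth toric centres lying over the fixed points of $\omega$. The centres have no odd cohomology, so $H_3(\tilde A,\Z)=H_3(A,\Z)$.

This group is generated by cycles that avoid the fixed points. Hence the map $\pi_*$ to $H_3(X,\Z)/\mathrm{torsion}$ is $\omega$-invariant and factors through $W$. It is surjective over $\Q$, and $H_3(X,\Q)$ maps onto $H_3(A/\langle\omega\rangle,\Q)=W_\Q$. So $b_3(X)=2\binom n3$.

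Let $Y$ be a homologically trivial one-cycle on $X_\C$. Then $3Y=\pi_*\pi^*Y$ in the Chow group. So the Abel--Jacobi invariant of $3Y$ is the image of $\alpha(Y')$, where $Y'$ is the pushforward of $\pi^*Y$ to $A$. It vanishes by Theorem \ref{main}(ii).

(b) Let $n=5$, and write $X_f$ for the threefold $x_4^3=f$. Allcock, Carlson and Toledo \cite{ACT} proved that the intermediate jacobians of the smooth threefolds $X_f$ are exactly the $A_u$ for which $u$ is not orthogonal to any $r\in\Lambda$ with $h(r,r)=1$. If $u$ were orthogonal to such an $r$, then $\C r/\Oc r$ would be an elliptic curve in $A$, contrary to Theorem \ref{main}(i). So $A\cong J(X_f)$ for some complex form $f$.

The morphism $f\mapsto J(X_f)$ to the moduli space of principally polarized abelian fivefolds is defined over $\Q$ (see \cite{Achter}). Its fibre over $A$ is a nonempty $k$-scheme of finite type, so we may choose $f$ over $k$. By a theorem of Voisin \cite{Voisin}, the minimal class is algebraic on the intermediate jacobian of every stably rational smooth complex cubic threefold. Now (b) follows from Theorem \ref{main}(iii).
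\end{proof}

\section{Appendix: computation of the cocycle}\label{appen}

\begin{thm}\label{cocycle}
Formula \eqref{kappa} holds for every $\gamma\in G$.
\end{thm}

The proof uses the following observation.

\begin{lem}\label{prism}
For all $a,a',b\in\Lambda$,
$$\alpha\big([a+a',b]-[a,b]-[a',b]\big)=\tfrac12\,a\wedge a'\wedge b\ \bmod W,$$
and the analogous formula holds in the second variable.
\end{lem}

\begin{proof}
Up to sign, the cycle bounds the product of the triangle with vertices $0,a,a+a'$ and the circle in the direction $b$. The integral of $\Omega$ over this product is $\pm\frac12a\wedge a'\wedge b$. The sign does not matter modulo $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
Let $a=\sum_ia_i$ with $a_i\in\Oc e_i$, and put
$$\sigma(a)=\sum_{i<j<k}a_i\wedge a_j\wedge a_k\in W.$$
Then
$$\sum_{i<j}a_i\wedge a_j\wedge a=\sigma(a),$$
because each triple of indices occurs three times, with signs $+,-,+$. Repeated use of Lemma \ref{prism} gives
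$$\alpha\Big([a,\omega a]-\sum_i[a_i,\omega a]\Big)=\frac\omega2\,\sigma(a),$$
$$\alpha\Big(\sum_i[a_i,\omega a]-\sum_{i,j}[a_i,\omega a_j]\Big)=\frac{\omega^2}2\,\sigma(a).$$
The sum of these two values is $\frac12\sigma(a)$ modulo $W$. Applying this to the vectors $a=\gamma e_l$, we obtain
$$\kappa(\gamma)=\frac12\sum_l\sigma(\gamma e_l)+\alpha(z),\qquad
z=\sum_{l,i,j}\epsilon_l\,[\gamma_{il}e_i,\ \omega\gamma_{jl}e_j]-z_0 .$$
The first term is the right-hand side of \eqref{kappa}. It remains to check that $\alpha(z)=0$.

Group the terms of $z$ according to the set $\{i,j\}$. The classes of these groups lie in different K\"unneth summands of $H_2(\T,\Z)$. Since $z$ is homologically trivial, so is each group. The group attached to $\{i,j\}$ is supported on the direct factor $(\C e_i+\C e_j)/(\Oc e_i+\Oc e_j)$ of $\T$, and so it bounds there. The form $\Omega$ restricts to zero on this factor. Hence $\alpha(z)=0$.
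\end{proof}

\end{document}
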